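# The loop O(n) model on random quadrangulations for n > 2: phase diagram and scaling limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-scale geometry of the rigid loop O(n) model on random quadrangulations for every n > 2. There is exactly one phase transition, and it is of third order. The scaling limit is the Brownian tree on one side, the Brownian sphere on the other, and the 3/2-stable tree at the transition. We also prove convergence to the Brownian sphere on the generic critical line for 0 < n ≤ 2.

## 1. Results

A *rigid loop configuration* on a planar quadrangulation is a set of disjoint simple cycles of the dual map that enter and leave faces through opposite sides. Faces visited by no loop are *empty*. For $n,g>0$, give a decorated quadrangulation the weight
$$n^{\#\text{loops}}\,g^{\#\text{empty faces}}.$$
This is the model of Borot, Bouttier and Guitter [BBG]. At fixed size, their weight per visited face can be absorbed into $g$.

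Let $Z_N$ be the total weight of rooted decorated quadrangulations of the sphere with $N$ faces. Let $Q_N$ be sampled proportionally to weight, and equip it with the graph distance using all its edges.

**Theorem 1.** For every $n>2$ there is $g_*\in(0,\infty)$ with the following property. For every $g>0$ there are $c_1,c_2,u_c>0$ such that $Z_N\sim c_1u_c^{-N}N^{\gamma-2}$, and $c_2N^{-\nu}Q_N$ converges in law for the Gromov–Hausdorff topology, as follows.

| Case | $\gamma$ | $\nu$ | Limit |
|---|---|---|---|
| (a) $g<g_*$ | $1/2$ | $1/2$ | Brownian continuum random tree |
| (b) $g=g_*$ | $1/3$ | $1/3$ | $3/2$-stable tree |
| (c) $g>g_*$ | $-1/2$ | $1/4$ | Brownian sphere |

In all cases the longest loop has length $O(\log N)$ with probability tending to 1. The function $g\mapsto u_c$ is analytic away from $g_*$, and is $C^2$ but not $C^3$ at $g_*$.

The value of $g_*$ is given in (8).

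**Theorem 2.** Let $0<n\le2$, and let $g$ be such that the critical point is generic, meaning $R_c<1/4$ in the notation of §2. Then the conclusions of case (c) hold.

### Previous results

- The phase diagram for $n<2$ was found in [BBG] and fully justified by Budd and Chen [Bu]. For $n=2$ see [ADH, Ka].
- For $n>2$, it follows from [BBG] that gaskets cannot have critical power-law face degrees. Eynard and Kristjansen [EK] and Durhuus and Kristjansen [DK] studied the analogous matrix model on triangulations and predicted the three values of $\gamma$ above. They did not obtain scaling limits.
- For Fortuin–Kasteleyn maps with $q>4$ at the self-dual point, tree limits were proved by Feng [Fe] in infinite volume and in the preprint [OA] in finite volume.
- The same three limits occur for block-weighted maps [FS, St], whose blocks are uniform given their sizes.
- The Brownian sphere is the expected limit in the generic phase; see [CK, §5.3]. The difficulty is that paths can take shortcuts through the interiors of loops. Local modifications of distances were controlled for triangulations by Curien and Le Gall [CL] and for quadrangulations by Lehéricy [Le]. Gaskets, however, have faces of all even degrees.

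To my knowledge, the uniqueness and order of the transition for $n>2$, and all the scaling limits in Theorems 1 and 2, are new. The theorems concern the rigid model only.

### Method

The starting idea comes from Bhatia, Gwynne and Sung [BGS], who use the cascade of loop perimeters of [CCM] to study supercritical Liouville quantum gravity. Their cascade is supercritical at large perimeters. Requiring the surface to be finite therefore suppresses large loops, and the surface degenerates to a tree.

Here the cascade is supercritical at large perimeters exactly when $n>2$, and finiteness again forces exponentially small loops. This lets us solve the gasket equation by Marchenko's method from inverse scattering (§2). Section 4 treats the tree phases. Sections 5 and 6 treat the sphere phase, through a first-passage theorem for gaskets.

Constants $c,C>0$ may depend on $n,g$ and change between lines. We write *w.h.p.* for probability tending to 1, and *w.o.p.* (with overwhelming probability) for probability $1-O(N^{-j})$ for every $j$.

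## 2. The phase diagram

### 2.1 The cascade

In §§2.1–2.2 we allow $g=0$. A *gasket* is a connected component of what remains after deleting the edges crossed by loops.

Let $F_l(u)$ count decorated quadrangulations with a boundary of length $2l$, with weight $u$ per vertex. The boundary need not be simple, and loops avoid the outer face. Put $F_0=u$ and $b_k=\binom{2k}{k}$.

Let $W_l(q;u)$ count bipartite maps with such a boundary and weight $q_k$ per inner face of degree $2k$. By [BBG, §§2.2, 3.1],
$$F_l=W_l(q;u),\qquad q_k=g\mathbf 1_{k=2}+nF_k,$$
$$R(q;u)=u+\tfrac12\sum_{k\ge1}q_kb_kR(q;u)^k,\qquad W_l=b_l\int_0^uR(q;u')^l\,du'.\tag{1}$$
Changing variables, and using $\partial_{q_k}R=\frac12b_kR^k\partial_uR$, gives
$$W_l=b_l\int_0^Rr^l\Big(1-\tfrac12\sum_kkq_kb_kr^{k-1}\Big)dr,\qquad \frac{\partial W_l}{\partial q_k}=\frac{l\,b_lb_kR^{l+k}}{2(l+k)}.\tag{2}$$

From now on $R=R(q(u);u)$, a power series in $u$ with nonnegative coefficients. Let $u_c>0$ be the radius of convergence of $F_1$, and put $R_c=R(u_c-)$. Coefficientwise, $2R\le F_1'$ and $nu^jF_l\le F_1$ for some $j=j(l)$. Hence $R$ and all the $F_l$ converge for $|u|<u_c$.

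Differentiating $F_l=W_l$ gives
$$F_l'=b_lR^l+\sum_{k\ge1}\sqrt{l/k}\,J_{lk}(R)F_k',\qquad J_{lk}(r)=\frac n2\,\frac{\sqrt{lk}\,b_lb_k\,r^{l+k}}{l+k}.\tag{3}$$
Up to diagonal conjugation, $J(R)$ is the mean offspring matrix of the cascade of loop perimeters. Norms below are taken on $\ell^2$.

**Lemma 3.** For $u<u_c$ we have $\|J(R(u))\|\le1$. Moreover $\|J(1/4)\|=n/2$. Hence $u_c<\infty$, and $R_c<1/4$ if $n>2$.

*Proof.* The positive vector $y_l=F_l'/\sqrt l$ satisfies $Jy\le y$. Schur's test gives the first claim.

Next, $\sqrt k\,b_k4^{-k}$ increases to $\pi^{-1/2}$. The Hilbert matrix $(1/(l+k))_{l,k\ge L}$ has norm $\pi$ for every $L\geq1$. This gives the second claim.

Since $R\ge u$, the first claim bounds $u_c$. If $n>2$, monotone convergence gives $\|J(r)\|>1$ for some $r<1/4$, so $R_c\le r$. ∎

When $R_c<1/4$, equation (1) gives the exponential bound
$$F_l(u_c)\le u_c(4R_c)^l.\tag{4}$$

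### 2.2 A Schrödinger equation

For $T<-\log4$, define
$$\kappa(t)=\frac n2\sum_{k\ge1}kb_k^2e^{kt},\qquad H\phi(t)=\int_{-\infty}^T\kappa(t+s)\phi(s)\,ds.$$
The operator $H$ is compact and positive semidefinite on $L^2(-\infty,T]$, so $1+H$ is invertible. For $k\ge0$ let $e_k(t)=e^{kt}$, and put
$$f_k=e_k-(1+H)^{-1}He_k,\qquad a_k(T)=f_k(T).$$
Thus $(1+H)f_k=e_k$. These functions do not depend on $g$.

After translation by $T$, the operator $H$ is analytic in $r=e^T$ on $|r|<1/4$. By the analytic Fredholm theorem, $a_k$ and $\int_{-\infty}^Te_lf_k$ (for $l+k\ge1$) are meromorphic in this disc and analytic near $[0,1/4)$. Also $a_k=r^k(1+O(r^2))$.

**Lemma 4.** For $l+k\ge1$,
$$\frac d{dT}\int_{-\infty}^Te_lf_k=a_la_k,\qquad a_l'a_k-a_la_k'=(l^2-k^2)\int_{-\infty}^Ta_la_k.\tag{5}$$

*Proof.* Let $K(T,\cdot)=-(1+H)^{-1}\kappa(T+\cdot)$. Differentiating $(1+H)f_k=e_k$ gives $\partial_Tf_k=a_kK$. Symmetry of $H$ gives
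$$a_l=e^{lT}+\int_{-\infty}^TK(T,s)e^{ls}\,ds.$$
These two facts prove the first identity.

Put $V(T)=2\frac d{dT}K(T,T)$ and $\Box K=K_{TT}-K_{ss}$. Integration by parts gives
$$\partial_T^2\int_{-\infty}^TK\phi-\int_{-\infty}^TK\phi''=V(T)\phi(T)+\int_{-\infty}^T(\Box K)\phi.$$
Use this with $\phi=\kappa(t+\cdot)$ in the equation defining $K$. The result is $(1+H)\Box K=-V\kappa(T+\cdot)$, that is, $\Box K=VK$.

Taking $\phi=e_k$ now gives $a_k''=(k^2+V)a_k$. The second identity follows by integrating the derivative of the Wronskian. ∎

Let $T_*$ be the first zero of $a_0$, or $-\log4$ if there is none. By (5), for $l>k$ the ratio $a_l/a_k$ increases strictly as long as both functions are positive. Hence all $a_l$ are positive on $(-\infty,T_*)$. If $T_*<-\log4$, then (5) also gives
$$a_0'(T_*)<0,\qquad a_l(T_*)>0\ \ (l\ge1),\qquad (a_2/a_1)'>0\ \text{ on }(-\infty,T_*].\tag{6}$$

Suppose $R(u)=e^T<1/4$, and set $f(t)=e^t-\frac12\sum_kkq_kb_ke^{kt}$. By (2), $F_k=b_k\int_{-\infty}^Te_kf$ for $k\ge0$. Substituting into the definition of $q_k$ gives $(1+H)f=e_1-6ge_2$. So $f=f_1-6gf_2$. With $A=a_1-6ga_2$, Lemma 4 yields
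$$\frac{du}{dT}=a_0A,\qquad \frac{dF_k}{dT}=b_ka_kA,\qquad 1-\tfrac12\sum_kkq_kb_kR^{k-1}=\frac AR.\tag{7}$$
In particular, $u$ and the $F_k$ are meromorphic functions of $R$ on $|R|<1/4$.

Suppose $R_c<1/4$. Then $T_c=\log R_c$ is the first zero of $a_0A$. Indeed, $du/dT$ cannot vanish earlier, because $R(u)$ is differentiable. If it did not vanish at $T_c$, then $F_1$ would be analytic at $u_c$, contradicting Pringsheim's theorem.

For $n>2$, apply this with $g=0$, so that $A=a_1$. It shows that $T_*<-\log4$ and $\|J(e^{T_*})\|\le1$. Define
$$g_*=\frac{a_1(T_*)}{6\,a_2(T_*)}\in(0,\infty).\tag{8}$$

### 2.3 The three cases

Now let $g>0$. By (6), the following holds at $T_c$.

- **(a)** If $g<g_*$, then $T_c=T_*$, $a_0$ has a simple zero, and $A>0$.
- **(b)** If $g=g_*$, then $T_c=T_*$, and both $a_0$ and $A$ have simple zeros.
- **(c)** If $g>g_*$, then $T_c<T_*$, $A$ has a simple zero, and $\|J(R_c)\|<1$.

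The last inequality uses $\|J(\rho r)\|\le\rho^2\|J(r)\|$ for $\rho\le1$.

The setting of Theorem 2 has the same properties as (c). There $\|J(R_c)\|<n/2\le1$. By (4) and Cauchy's estimate, $(F_l'/\sqrt l)\in\ell^2$ for $|u|<u_c$. So (3) shows that $F_1'=2a_1/a_0$ stays bounded, and (6) forces $T_c<T_*$. From now on, "case (c)" includes this setting.

**Singularities.** Let $|u_0|=u_c$ with $u_0\ne u_c$. The coefficients of $u$ and $u^2$ in $R$ are positive, so $|R(u_0)|<R_c$. By (3), the vector $(F_l'/\sqrt l)$ stays bounded in $\ell^2$ as $u\to u_0$. Differentiating (1) gives
$$R'\Big(1-\tfrac12\sum_kkq_kb_kR^{k-1}\Big)=1+\tfrac n2\sum_kF_k'b_kR^k.$$
The subtracted sum is at most 1 at $u_c$ and has strictly smaller modulus at $u_0$. So $R'$ stays bounded, and $du/dR\neq0$ at $R(u_0)$. Therefore $R$ and $F_1$ continue analytically through $u_0$.

Near $u_c$, put $s=T_c-T$ and use (7).

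- In (a), $u_c-u\sim cs^2$ and $F_1(u_c)-F_1\sim c's$.
- In (b), $u_c-u\sim cs^3$ and $F_1(u_c)-F_1\sim c's^2$.
- In (c), $u_c-u\sim cs^2$, and $F_1'=2a_1/a_0$ has a nonzero term linear in $s$.

The transfer theorem [FlS, Ch. VI] gives $[u^N]F_1\sim cu_c^{-N}N^{\gamma-2}$, with $\gamma$ as in Theorem 1. In case (c) it also gives $[u^N]R\sim cu_c^{-N}N^{-3/2}$.

**Order of the transition.** We have $u_c(g)=\int_{-\infty}^{T_c(g)}a_0A$, which is affine for $g\le g_*$. For $g\ge g_*$, the function $T_c(g)$ is analytic with nonzero derivative, by (6). There
$$u_c'=-6\int_{-\infty}^{T_c}a_0a_2,\qquad u_c''=-6\,(a_0a_2)(T_c)\,T_c'.$$
Thus $u_c'$ and $u_c''$ are continuous at $g_*$, while $u_c'''(g_*+)=-6a_0'a_2(T_c')^2\ne0$.

**Rooting.** Gluing the two boundary edges identifies $[u^{N+2}]F_1$ with the part of $Z_N$ in which the root edge is uncrossed. Of the $2N$ edges, exactly $N+\#\{\text{empty faces}\}$ are uncrossed. Since $u_c(g)$ is differentiable, Chernoff's bound shows that the proportion of empty faces converges in probability to a constant.

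This proves the asymptotics of $Z_N$. It also shows that conditioning the root edge to be uncrossed changes the law of the unrooted map by $o(1)$ in total variation.

## 3. Slices and a priori bounds

From now on, weights are evaluated at $u=u_c$ unless stated otherwise.

We recall the slice decomposition of Bouttier and Guitter [BG]. Take a bipartite map with a marked edge and a marked vertex $o$. Label vertices by their distance to $o$, shifted so that the marked edge has labels $0$ and $-1$. Cutting along the leftmost geodesic to $o$ gives a *slice*, a map bounded by a base edge and two geodesics. The *level* of a slice is the larger label of its base.

A slice of level $j$ is either trivial (a single edge) or has a face of some degree $2k$ under its base. The other sides of this face form a $\pm1$ path from $j$ to $j-1$. Each of its $k$ down-steps is the base of a child slice. All $b_k/2$ paths and all choices of children occur.

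In the resulting genealogy, trivial slices correspond to the vertices other than $o$, with level equal to label. The number of nodes is the number of edges plus one.

In cases (b) and (c), apply this to gaskets, keeping the content of each face. The *size* of such a decorated slice is its total number of vertices other than $o$. Decorated slices have total weight $R_c$, so normalizing gives a probability law.

Under this law the genealogy is a branching random walk. Its offspring probabilities are $u_c/R_c$ for $k=0$ and $\frac12q_kb_kR_c^{k-1}$ for $k\ge1$. It is critical by (7) and has exponential tails by (4).

The mean measure of the children's displacements is therefore a probability law $P$. It has exponential tails, charges $0$ and $\pm1$, and is symmetric by reversal and reflection of the path. Expected sums over a generation are expectations for the random walk with step law $P$; this is the *many-to-one formula*.

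A *chain* is a sequence of loops in which consecutive loops border a common gasket and each loop separates its two neighbours.

**Lemma 5.** Fix $\varepsilon>0$. The following hold for $Q_N$.

1. The probability of a loop of length at least $k$ is at most $N^Ce^{-ck}$.
2. W.o.p., every chain of at least $\log^2N$ loops contains a loop of length 2. In case (c), w.o.p. there is no such chain.
3. In cases (b) and (c), w.o.p. every gasket with $s$ edges has diameter at most $s^{1/4}N^\varepsilon$.
4. For some $C_0\ge1$, w.o.p. $d_G(x,y)\le C_0(d_{Q_N}(x,y)+\log^2N)$ for every gasket $G$ and all $x,y\in G$.

*Proof.* A map has at most $4N$ rootings, and $Z_Nu_c^N\ge cN^{-5/2}$. So the probability that some structure occurs is at most $N^C$ times the total weight of maps rooted at such a structure.

(1) Maps rooted at a loop of length $2k$ have weight at most $CF_k^2$. Apply (4). This also proves the assertion on loop lengths in Theorem 1.

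(2) By (2)–(4), maps rooted at the first loop of a chain of $j$ loops have weight at most $C\|J(R_c)\|^{j-1}$. Forbidding length 2 deletes the first row and column of $J(R_c)$. This operator is compact with positive entries, so the deletion strictly decreases its norm.

(3) Mark an edge and a vertex of the gasket. Its genealogy has $s+1$ nodes. By [ADJ], a critical finite-variance Galton–Watson tree of this size has height at least $h$ with probability at most $Ce^{-ch^2/s}$.

So we may assume that the height is at most $s^{1/2}N^\varepsilon$. Many-to-one and Chernoff's bound then exclude levels of absolute value above $s^{1/4}N^\varepsilon/5$.

(4) Take a shortest sequence $x=x_0,\phi_1,x_1,\dots,\phi_j,x_j=y$ of successively incident vertices and faces of $G$. Its terms are distinct, and $j\le d_{Q_N}(x,y)$. If $\phi_i$ has degree $2l_i$, then $d_G(x,y)\le l:=\sum l_i$.

Split $x_1,\dots,x_{j-1}$ so as to merge these faces into one boundary face of degree $2l$. Given the $l_i$, this operation has at most $\prod2l_i$ inverses. Hence the weight for given $j$ and $l$ is at most
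$$u_c^{1-j}\Big(\sum_k2kq_k\Big)^jF_l\le C^j(4R_c)^l.$$
Sum over $j$ and $l>C_0(j+\log^2N)$, with $C_0$ large. ∎

## 4. The tree phases

Let $\alpha=2$ in case (a) and $\alpha=3/2$ in case (b), so that $\nu=1-1/\alpha$. By §2.3 we may work with *discs*, meaning decorated quadrangulations with boundary length 2. The single edge is the trivial disc.

### 4.1 A tree with one node per face

A *core* is a nontrivial disc with no 2-cycle of uncrossed edges other than its boundary. Every nontrivial disc arises uniquely from a core by replacing each uncrossed non-root edge with a disc.

To find the core, first cut at the uncrossed edge parallel to the root that is nearest to it. Then collapse the maximal uncrossed 2-cycles lying between these two edges. Their interiors are disjoint, since 2-cycles on different pairs of vertices cannot cross. Weights are multiplicative in this decomposition.

A core with $k$ faces has $2k$ non-root edges, of which at most $k$ are crossed. By a fixed rule, designate exactly $k$ of its uncrossed non-root edges as *slots*.

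Define a *piece* recursively: it is either the trivial disc, or a core whose remaining uncrossed non-root edges have been replaced with pieces. A piece has as many slots as faces. Every disc is uniquely a piece with a disc inserted in each slot. Thus a disc with $N$ faces is a plane tree of $N+1$ pieces.

Let $D(u)=F_1/u^2$ count discs by faces, and let $\Phi(y)$ count pieces by faces. Then $D=\Phi(y)$ with $y=uD$. Put $y_c=u_cD(u_c)$. The tree of pieces is a Galton–Watson tree conditioned on having $N+1$ nodes, with offspring generating function $\Phi(y_cz)/\Phi(y_c)$. Given the tree, the pieces are independent.

By §2.3, $u_c-u\sim c(y_c-y)^\alpha$. Since $\Phi=y/u$,
$$\Phi(y_cz)/\Phi(y_c)=z+(c+o(1))(1-z)^\alpha\qquad(z\uparrow1).$$
So the offspring law is critical. It charges $0$ and $1$.

- In case (a), $dy/dT\ne0$ at $T_c$. Hence $\Phi$ is analytic at $y_c$, and the law has exponential tails.
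- In case (b), Karamata's Tauberian theorem gives a tail asymptotic to $ck^{-3/2}$.

By the theorems of Aldous [Al] and Duquesne [Du], the tree rescaled by $N^{-\nu}$ converges to a multiple of the $\alpha$-stable tree. For $\alpha=2$ this is the Brownian tree.

### 4.2 Pieces are small

We claim that w.o.p. every piece has diameter at most $N^{0.27}$. In case (a) this follows from the exponential tails.

For case (b), consider a core containing a loop of length 2. The inner side of that loop must be a single edge, and its outer side must be the boundary. So the core has two faces and two uncrossed non-root edges, and both are slots.

Consequently, the disc inside any loop of length 2 is inserted in a slot. In the chain of loops separating two vertices of one piece, only the first and last can therefore have length 2. Lemma 5(2) and (3) prove the claim, since inserting discs in slots does not change distances within a piece.

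Now drop the conditioning on size. Let $\mathcal N$ be the number of faces of the disc. Let $k$ and $\Delta$ be the number of faces and the diameter of its root piece. Then
$$\mathbb E[k\Delta]<\infty.\tag{9}$$
In case (a) this is clear. In case (b), the claim gives $\mathbb E[k\Delta]\le C+\mathbb E[k\mathcal N^{0.27}]$. Given $k$, the variable $\mathcal N$ is a sum of $k$ independent variables with tails of order $x^{-2/3}$. Hence $\mathbb E[\mathcal N^{0.6}\mid k]\le Ck$, and Jensen's inequality gives $\mathbb E[\mathcal N^{0.27}\mid k]\le Ck^{0.45}$. Since $\mathbb E k^{1.45}<\infty$, (9) follows.

### 4.3 Distances

We use the spine argument familiar from block-weighted maps [FS, St]. Root each inserted disc at the endpoint of its slot that is nearer to the root vertex of the parent piece. This endpoint is unique by bipartiteness. Call its distance from the parent's root vertex the *increment* of the slot.

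The distance $h(z)$ from the global root to the root vertex of a piece $z$ is the sum of the increments along the ancestral line of $z$. By many-to-one, these sums are governed by a random walk with nonnegative steps. Its mean step $\bar\xi$ is finite by (9). It is positive because the two-face core of §4.2 has a slot of increment 1.

Truncate the steps at $N^{0.27}$, so that their variance is at most $\bar\xi N^{0.27}$. For fixed $K$ and $j\le KN^\nu$, Bernstein's inequality shows that the sum of $j$ steps differs from $j\bar\xi$ by more than $\varepsilon N^\nu$ with probability at most $C\exp(-cN^{\nu-0.27})$.

This bound survives summation over $j$ and conditioning on the size. The rescaled height of the tree is tight, so
$$N^{-\nu}\max_z\big|h(z)-\bar\xi\,|z|\big|\to0\quad\text{in probability},$$
where $|z|$ is the generation of $z$.

Finally, discs are attached along single edges. So the distance between vertices of pieces $z$ and $z'$ equals $h(z)+h(z')-2h(z\wedge z')$ up to $O(N^{0.27})$, where $z\wedge z'$ is their last common ancestor. Thus $Q_N$ is within Gromov–Hausdorff distance $o(N^\nu)$, in probability, of $\bar\xi$ times the tree. This proves cases (a) and (b). ∎

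## 5. Case (c): a giant gasket

The size of a decorated slice equals $s$ with probability asymptotic to $cs^{-3/2}$. Let $\Sigma_p$ be the total size of $p$ independent slices. Gnedenko's local limit theorem and Doney's local large deviation theorem [Do] give
$$\mathbb P(\Sigma_p=s)\le C\min(p^{-2},\,ps^{-3/2}).\tag{10}$$

Let $\mathbb P_N^\bullet$ be the law of a decorated slice conditioned on size $N+1$. It describes a decorated quadrangulation with $N$ faces, a marked gasket $G$, and a marked edge and vertex $o$ of $G$.

**Lemma 6.** Under $\mathbb P_N^\bullet$:

1. The numbers of vertices and of edges of $G$, and the sum of $k(k-1)$ over its faces of half-degree $k$, are each asymptotic in probability to a positive constant times $N$. W.o.p. all face degrees are at most $\log^2N$.
2. W.h.p., no face of $G$ contains more than $N^{3/4}$ vertices.
3. The law of the unmarked decorated map is within $o(1)$ in total variation of the law of the unrooted $Q_N$.

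*Proof.* List the $s$ nodes of the genealogy in depth-first order. Let $\sigma_i=1$ if the $i$th node is trivial. Otherwise let $\sigma_i$ be the number of vertices inside its face. Before conditioning, the nodes form an initial segment of an i.i.d. sequence. The conditioning is $\sum_{i\le s}\sigma_i=N+1$.

By (7), slices with a marked node have generating function $RY$, where $Y=R/A$. Weighting the node by $\sigma_i$ gives $\Psi Y=uR'$, where
$$\Psi=u+\tfrac n2\sum_kuF_k'b_kR^k=u/a_0,\qquad \mathbb E\sigma_1=\Psi(u_c)/R_c<\infty.$$
The transfer theorem gives $[u^j]Y\sim cu_c^{-j}j^{-1/2}$ and $[u^j]\Psi=O(u_c^{-j}j^{-3/2})$. Comparing the singularities of $RY$ and $\Psi Y$ gives $\mathbb E_N^\bullet s\sim N/\mathbb E\sigma_1$.

(1) The $\sigma_i$ are nonnegative, so Chernoff's bound gives $s\le(1+\varepsilon)N/\mathbb E\sigma_1$ w.o.p. Together with the mean, this implies $s/N\to1/\mathbb E\sigma_1$ in probability. The other statistics are sums or maxima of i.i.d. functions of the offspring numbers, which have exponential tails. The required estimates hold w.o.p. and so survive the conditioning.

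(2) The expected number of such faces is at most
$$CN^{-3/4}N^{3/2}\sum_{N^{3/4}<j\le N+1}j^{-3/2}(N+2-j)^{-1/2}=O(N^{-1/8}).$$

(3) The density of the first law with respect to the second is proportional to the bounded variable
$$X=N^{-2}\sum_{\text{gaskets }G'}|V(G')|\,|E(G')|.$$
By (1) and (2), $X$ converges to a positive constant under $\mathbb P_N^\bullet$. It suffices to show that $1/X$ is tight for $Q_N$. Then $X$ converges to the same constant for $Q_N$, and the density tends to 1.

Condition the root edge to be uncrossed, and mark a uniform vertex. Iterating (3) gives
$$F_1'=\sum_{j,p}\psi_{j,p}R^p,\qquad\psi_{j,p}\ge0,$$
where $j$ counts the loops separating the root from the marked vertex. Since $\|J(r)\|<1$ for some $r>R_c$, the terms $\psi_{j,p}R_c^p$ decay exponentially in $j+p$. By (10), the laws proportional to $\psi_{j,p}[u^{N+1}]R^p$ are tight in $(j,p)$.

Formulas (1) and (2) hold for any vertex weight. So the expansion remains valid with an extra variable marking the vertices of the $j+1$ gaskets between the root and the marked vertex. Given $(j,p)$, their number is one plus a variable distributed as the number of trivial nodes in $p$ independent slices conditioned on total size $N+1$.

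Apply (1) to the largest of these slices. W.h.p., one of the $j+1$ gaskets has at least $cN/(p(j+1))$ vertices. This proves tightness of $1/X$. ∎

We now work under $\mathbb P_N^\bullet$. Let $d$ be the graph distance of $G$, and let $d'\le d$ be the distance in the whole quadrangulation.

Given its face degrees, $G$ is uniform. Marzouk [Ma] proves that such maps, rescaled by $(\sum k(k-1))^{-1/4}$, converge to a multiple of the Brownian sphere provided $\max k=o((\sum k(k-1))^{1/2})$. The convergence is in the Gromov–Hausdorff–Prokhorov sense, for the uniform measure on vertices. By Lemma 6(1), it applies to $(G,N^{-1/4}d)$.

The limit is a geodesic space homeomorphic to the sphere [LP], so it has no cut point. Its measure has full support. By Skorokhod representation and compactness, for each $\varepsilon>0$ there is $\chi>0$ such that, for large $N$, the following hold with probability at least $1-\varepsilon$.

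- **(G1)** Every ball of radius $\varepsilon N^{1/4}/2$ in $G$ contains at least $\chi N$ vertices and at least $\chi N$ edges.
- **(G2)** If a vertex set separates two vertices that are both at distance at least $\varepsilon N^{1/4}/2$ from it, then its diameter is at least $\chi N^{1/4}$.

By Lemma 6(2) and Lemma 5(2)–(3), w.h.p. every vertex of the quadrangulation is within distance $N^{1/5}$ of $G$. It therefore remains to prove that, for a constant $\mu>0$,
$$N^{-1/4}\max_{x,y\in G}|d'(x,y)-\mu\,d(x,y)|\to0\quad\text{in probability}.\tag{11}$$

## 6. Case (c): comparison of distances

As in [CL], we obtain $\mu$ by subadditivity. Our layers are made of slices and have uneven boundaries. A coupling will show that this unevenness is quickly forgotten.

### 6.1 Rows

A *row at level $r$* consists of a $\pm1$ path from $r$ to $r$ that never exceeds $r$, called its *top*, with a slice attached to each down-step. The sides of the slices are glued according to labels. We use the following features of the slice decomposition.

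**Descending paths.** From each corner of the top starts a leftmost geodesic, along which the label decreases by one at each step. We call it the *descending path*, and prolong it by a pendant ray below the lowest vertex. It separates the slices on its left from those on its right. If two corners and all slices between them have labels at least $r-h$, their descending paths merge by label $r-h$. The corners are then within distance $2h$.

**Expansion.** To *expand* a slice to level $r$, reveal the faces, with their contents, of all nodes whose ancestral line stays above $r$. The unrevealed children form a row at level $r$, possibly reduced to a vertex. Given the revealed part, they are independent slices. The revealed part meets this row only along its top, which contains every revealed vertex of label at most $r$.

**Concatenation.** Expanding consecutive slices of levels above $r$ gives the concatenation of their rows. The junctions lie on the descending paths between the original slices.

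In $G$, the first and last descending paths are glued together, so its rows are cyclic.

Let $v(x)$ be the probability that a slice of level $x\ge1$ has a descendant of level at most 0.

**Lemma 7.** Expand a slice of level $x\ge1$ to level 0.

1. We have $cx^{-2}\le v(x)\le Cx^{-2}$.
2. The row contains one slice in expectation. The expected number of its slices of level at most $-j$ is at most $Ce^{-cj}$, uniformly in $x$.
3. The laws of the tops obtained from levels $x$ and $x+1$ differ by $O(x^{-5/2})$ in total variation.

*Proof.* (1) The number of nodes in generation $x^2$ with level at most 0 has mean at least $c$ and second moment at most $Cx^2$. This gives the lower bound.

For the upper bound, let $\eta(x)=\min(1,K^2/x^2)$ for $x>0$, and $\eta(x)=1$ otherwise. With positive probability, a slice has exactly two children, both with displacement 0. Writing $z_i$ for the displacements, we get for $x>K$
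$$1-\mathbb E\prod_i(1-\eta(x+z_i))\le P\eta(x)-c\,\eta(x)^2\le\eta(x)+(CK^2-cK^4)x^{-4}.$$
The last step uses Taylor's formula and the symmetry and exponential tails of $P$. For large $K$, induction on the number of generations gives $v\le\eta$.

(2) Apply many-to-one at the first passage to level 0 or below. The walk is recurrent, and its overshoot has uniformly exponential tails.

(3) Let $\Lambda_x$ be the law of the top restricted to nonempty rows, so that its mass is $v(x)$. Put $\Lambda_x=0$ for $x\le0$, and decompose at the first face. Faces of half-degree above $x/2$ are exponentially unlikely. For other faces, the error caused by two or more children giving nonempty rows is $O((\sum_iv(x+z_i))^2)$. Hence
$$\Big\|\Lambda_x-\sum_zP(z)\Lambda_{x+z}\Big\|\le Cx^{-4}.$$

Let $S$ be the sum of $x$ steps of law $P$. During these steps the walk stays within $x/2$ of its start, except with probability $Ce^{-cx}$. Iterating $x$ times gives $\|\Lambda_y-\mathbb E\Lambda_{y+S}\|\le Cx^{-3}$ for $y=x$ and $y=x+1$.

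By aperiodicity, the laws of $S$ and $S+1$ differ by $O(x^{-1/2})$. Each relevant $\Lambda_{y+S}$ has mass $O(x^{-2})$, and the claim follows. ∎

### 6.2 The time constant

For a large integer $m$, put
$$t=\lfloor m^{19/20}\rfloor,\qquad w=\lceil m^{41/20}\rceil.$$
Call a row *smooth* if its top stays within $m^{1/20}$ of its level.

Take $p$ consecutive independent slices with levels in $[-m^{1/20},0]$, and expand them to level $-t$. Let $z_i$ be the junction following the contribution of the first $i$ slices. Let $\tau_i\le m-t$ be the $d'$-distance, *inside the resulting row*, from $z_i$ to the vertices of label at most $-m$. Define $\tau(m)$ to be $\tau_w$ when $p=2w$ and all initial levels are 0.

Apply Lemma 7(3) to each slice separately. For $p\le2w$, changing the initial levels to 0 changes the law of the row and its junctions by
$$O(w\,m^{1/20}t^{-5/2})=O(m^{-1/4}).\tag{12}$$
Adding slices on either side can only shorten distances. So, if $p\le w$, then for all $i$ and $x$,
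$$\mathbb P(\tau_i<x)\le\mathbb P(\tau(m)<x)+O(m^{-1/4}).\tag{13}$$

We construct paths by the following *steps*. Suppose we are at a corner of the top of a row at level $r$. The *window* consists of the nearest $w$ slices on each side, or as many as exist. The step is *good* if the row is smooth and the window has $2w$ slices.

- In a good step, descend to level $r-t$, then follow a path realizing $\tau_w$ for the window.
- Otherwise, follow the descending path until the label is at most $r-m$.

Each step has length at most $m$. It ends on the top of the row at level $r-m$, and is determined by the expansion to that level. By (12), the conditional expected length of a good step is at most
$$\mathbb E\tau(m)+Cm^{19/20}.\tag{14}$$

**Lemma 8.** There is $\mu\in[0,1]$ such that $\tau(m)/m\to\mu$ in probability and in mean.

*Proof.* Let $m^2\le M\le m^4$. We bound $\tau(M)$ by making at most $M/m+1$ steps at scale $m$. Call a slice *long* if it has a descendant of level at most $-3M$. Lemma 7 gives three estimates.

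- There is initially a long slice on each side of the starting corner, except with probability $2\exp(-cM^{1/20})$.
- All rows used are smooth, except with probability $m^C\exp(-cm^{1/20})$.
- Some window in a smooth row contains a long slice with probability at most $(M/m+1)\,2w\,v(M)=O(m^{-19/20})$.

Outside these exceptional events, all steps are good. Indeed, suppose there is a long slice on each side of the current corner and none in its window. Then the window is full. The next corner lies in the expansion of the window, so it again has a long slice on each side.

By (14),
$$\frac{\mathbb E\tau(M)}M\le\frac{\mathbb E\tau(m)}m+Cm^{-1/20}.$$
Iterating through $m,m^2,m^4,\dots$ extends this to all $M\ge m^2$, because the errors are summable. Hence $\mathbb E\tau(m)/m$ has a limit $\mu$.

Now take $m=\lfloor\sqrt M\rfloor$. Azuma's inequality applied to the steps shows that $\mathbb P(\tau(M)>(\mu+\varepsilon)M)\to0$. Since $\tau(M)/M$ is bounded and its mean tends to $\mu$, it converges in probability. ∎

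### 6.3 Transfer to the sphere

Let $\rho$ be the endpoint with label 0 of the marked edge. Put $L=d(\rho,o)$, so that $o$ has label $-L$.

**Proposition 9.** Under $\mathbb P_N^\bullet$, we have $N^{-1/4}(d'(\rho,o)-\mu L)\to0$ in probability.

*Proof of the upper bound.* Let $m=\lfloor N^{1/10}\rfloor$. Starting from $\rho$, make steps in the cyclic rows until the row is empty. This takes at most $L/m+1$ steps, and the resulting path visits $o$.

We examine the first $N$ steps under the unconditioned law. All estimates will hold w.o.p., so they survive the conditioning.

All these rows are smooth w.o.p. A smooth row with fewer than $2w$ slices survives another $m^2$ levels with probability at most $Cw/m^4\le1/2$. So w.o.p. at most $m\log^2N$ steps are not good. Their total length is at most $m^2\log^2N=o(N^{1/4})$.

By (14) and Azuma's inequality, w.o.p. for every $j\le N$ the good steps among the first $j$ have total length at most $(\mu+\varepsilon)jm+\varepsilon N^{1/4}$. This proves the upper bound.

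*Proof of the lower bound.* Fix a small $\varepsilon>0$, and take $\chi$ as in (G1)–(G2). Choose $K$ such that $L\le KN^{1/4}$ with probability at least $1-\varepsilon$. Fix $0<\delta<\min(\varepsilon/4,\chi/(100C_0))$, and put $m=\lfloor\delta N^{1/4}\rfloor$.

Consider the levels $r=-jm$ with
$$\varepsilon N^{1/4}\le|r|\le\min(L,KN^{1/4})-\varepsilon N^{1/4}.$$
Their number is bounded. For each, let $\mathcal C$ and $\mathcal C'$ be the cyclic rows at levels $r$ and $r-t$. They are smooth w.o.p. Let $p$ be the number of slices of $\mathcal C$. In Steps 1–3 we fix $j$ and bound probabilities on the event that $r$ is one of these levels.

**Step 1: $p$ is of order $\sqrt N$.** By (G1), applied around $o$, the slices of $\mathcal C$ have total size at least $\chi N/2$. The conditioning event has probability of order $N^{-3/2}$. By (10), the conditional probability of having this total size and $p\le\lambda\sqrt N$ is at most
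$$CN^{3/2}\,v(|r|)\,\lambda\sqrt N\,(\chi N)^{-3/2}=O(\lambda).$$
Since $\mathbb Ep=1$, Markov's inequality and (10) give $\mathbb P_N^\bullet(p>\sqrt N/\lambda)=O(\lambda^3)$.

Choose $\lambda$ so that, with probability at least $1-2\varepsilon$, we have $\lambda\sqrt N\le p\le\sqrt N/\lambda$ at all the levels. Restrict to this event. In particular, $p\le w$ for large $N$.

**Step 2: removing the conditioning.** Suppose an event $E$ does not depend on a set of at least $\lambda'\sqrt N$ slices of $\mathcal C$, chosen from the revealed part. Apply (10) to the total size of those slices. This gives
$$\mathbb P_N^\bullet(E)\le CN^{3/2}\,v(|r|)\,(\lambda'\sqrt N)^{-2}\,\bar p(E)\le C(\varepsilon,\lambda')\,\bar p(E).\tag{15}$$
Here $\bar p(E)$ is the supremum, over revealed parts, of the unconditioned probability of $E$ given that part.

**Step 3: blocks.** Divide the slices of $\mathcal C$ into $B$ consecutive blocks of nearly equal length. Each block contributes an arc of $\mathcal C'$.

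The function $v$ is monotone, $v(\varepsilon m)=O(m^{-2})$, and $t=o(m)$. By the pigeonhole principle, we can choose an integer $h\in[\varepsilon m,2\varepsilon m]$ with
$$v(h-t)-v(h+t)=o(m^{-2}).$$
Call a slice of $\mathcal C'$ *deep* if its genealogy reaches level $r-t-h$ or below.

Let $U$ be the number of deep slices contributed by one slice of $\mathcal C$. By Lemma 7,
$$v(h+t)\le\mathbb P(U\ge1)\le v(h),\qquad \mathbb EU\le v(h-t)+Ce^{-ct}.$$
Thus $\mathbb P(U\ge2)=o(m^{-2})$. So a given block contributes two or more deep slices with probability $o(1)+O(B^{-2})$.

This event ignores at least half the slices, so (15) applies with a constant independent of $B$. Taking $B$ large, we obtain the following at all the levels, outside an event of probability $\varepsilon+o(1)$.

- **(B1)** Each block contributes at most one deep slice. Hence each corner on its arc is within $2h$ of an end of the arc, by a path in that block's expansion, and the arc has diameter at most $4h+1$.

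Now fix $B$. Deleting one block leaves a linear list of slices. By (13), Lemma 8, and (15) applied with the deleted block, the following holds w.h.p.

- **(B2)** Whichever block is deleted, $\tau_i\ge(\mu-\varepsilon)m$ at every block endpoint $i$ of the remaining list.

**Step 4: crossing a layer.** Take a $d'$-geodesic from $\rho$ to $o$. Let $z$ be its last vertex on the top of $\mathcal C'$. Let $\Gamma$ be its portion from $z$ to the next vertex of label at most $r-m$. Then $\Gamma$ stays in $\mathcal C'$. The portions for different levels are disjoint, since the tops are nested and smooth.

We claim that $\Gamma$ has length at least $(\mu-5\varepsilon)m$. We may assume that its length is at most $m$. By Lemma 5(4), its vertices in $G$ are then within $d$-distance $2C_0m$ of $z$.

The top of $\mathcal C'$ separates $\rho$ from $o$. By (G2), it contains a vertex at distance at least $\chi N^{1/4}/2$ from $z$. By (B1), some block has its whole arc at distance at least $\chi N^{1/4}/3$ from $z$.

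Consider the descending path from either end of that arc. By the triangle inequality and comparison of labels, its $i$th vertex is at distance at least
$$\max\big(\chi N^{1/4}/3-i,\ i-m^{1/20}\big)\ge\chi N^{1/4}/7>2C_0m$$
from $z$. So $\Gamma$ avoids both descending paths. It is therefore a path in the linear row obtained by deleting that block.

By (B1), $z$ is within $2h\le4\varepsilon m$ of a block endpoint in this row. Now (B2) proves the claim.

Summing over the levels gives
$$d'(\rho,o)\ge\mu L-C(K+1)\varepsilon N^{1/4}$$
with probability at least $1-C\varepsilon-o(1)$. More precisely, the error is at most $5\varepsilon L+C\varepsilon N^{1/4}$, with $C$ an absolute constant. Since $N^{-1/4}L$ is tight and $\varepsilon$ is arbitrary, the lower bound follows. ∎

**Proof of (11).** Given the decorated map and $G$, the marked edge and vertex are independent and uniform in $G$. The function $d'-\mu d$ is 2-Lipschitz for $d$ in each variable.

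Suppose its absolute value exceeds $4\varepsilon N^{1/4}$ at some pair, and that (G1) holds. Then it exceeds $\varepsilon N^{1/4}$ at $(\rho,o)$ with conditional probability at least $c\chi^2$. By Proposition 9, this situation has probability tending to 0. Decreasing $\chi$ makes the probability of (G1) arbitrarily close to 1, which proves (11).

Finally, Lemma 5(4) gives $\mu\ge1/C_0>0$. This completes case (c), and with it the proofs of Theorems 1 and 2. ∎
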